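\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tp}{\mathsf{T}}

\begin{document}

\title[Hamilton decompositions of sparse regular expanders]{HAMILTON DECOMPOSITIONS OF REGULAR EXPANDERS OF POLYLOGARITHMIC DEGREE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large $d$-regular digraph on $n$ vertices with second singular value at most $(1-\gamma)d$ has a decomposition into Hamilton cycles, provided that $d\ge(\gamma^{-1}\log n)^{80}$. Analogous results hold for bipartite digraphs and for undirected graphs. This extends the approximate decomposition theorem of Osthus and Staden, and the exact decomposition theorem of K\"uhn and Osthus, from expanders of linear degree to expanders of polylogarithmic degree. It also confirms a conjecture of Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov on $(n,d,\lambda)$-graphs whenever the degree exceeds a fixed power of $\log n$. The proof does not use the regularity lemma.
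\end{abstract}

\maketitle

\section{Introduction}

A graph or digraph has a \emph{Hamilton decomposition} if its edge set can be partitioned into Hamilton cycles. Such a (di)graph must be regular, and one would like to know how much expansion has to be added to regularity in order to force a decomposition.

For dense digraphs, this question is answered by robust expansion, a notion due to K\"uhn, Osthus and Treglown~\cite{KOT}. A digraph $G$ on $n$ vertices is a \emph{robust $(\nu,\tau)$-outexpander} if, whenever $S\subseteq V(G)$ and $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ inneighbours in $S$. Osthus and Staden~\cite{OS} showed that an $r$-regular robust outexpander of linear degree contains $r-o(r)$ edge-disjoint Hamilton cycles. Building on this, K\"uhn and Osthus obtained an exact decomposition, and thereby proved Kelly's conjecture for large regular tournaments.

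\begin{theorem}[\cite{KO}]\label{dense}
Given $\alpha>0$, there is $\tau>0$ such that the following holds for each $\nu>0$ and all sufficiently large $n$. If $r\ge\alpha n$, then every $r$-regular robust $(\nu,\tau)$-outexpander on $n$ vertices has a Hamilton decomposition.
\end{theorem}

Further applications are given in~\cite{KO2}, and a bipartite version is due to Granet~\cite{Gr}. These proofs rely on the regularity lemma and so require linear degree.

In sparser expanders, the known general results give a single Hamilton cycle or an approximate decomposition. Lo and Patel~\cite{LP} found a Hamilton cycle in robust outexpanders for which $\nu$ is a small negative power of $n$. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose non-trivial eigenvalues have absolute value at most $\lambda$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} proved that these graphs are Hamiltonian if $d/\lambda$ exceeds a large constant. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL} found $(1-\varepsilon)d/2$ edge-disjoint Hamilton cycles if $d/\lambda\ge C(\varepsilon)$. They conjectured that there is a Hamilton decomposition if $d$ is even and $d/\lambda$ exceeds an absolute constant. Under the weaker assumption $\lambda\le(1-\gamma)d$, Brada\v{c} and Janzer~\cite{BJ} found a Hamilton cycle when $d\ge(\gamma^{-1}\log n)^{10^9}$, and they proved a similar result for bipartite graphs. In the non-bipartite case, M\"uyesser~\cite{Mu} improved the bound to $d\ge C\gamma^{-6}\log^3n$.

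We show that hypotheses of this last kind already force an exact decomposition, even for digraphs. For a bipartite graph $B$, let $\sigma(B)$ be the second largest singular value of its biadjacency matrix. We call $B$ \emph{$(d,\gamma)$-expanding} if it is $d$-regular and $\sigma(B)\le(1-\gamma)d$. Given a digraph $G$ and $X,Y\subseteq V(G)$, let $G[X,Y]$ be the bipartite graph on disjoint copies of $X$ and $Y$ formed by the edges of $G$ from $X$ to $Y$. We call $G$ a \emph{$(d,\gamma)$-expander of period $p$} if $V(G)$ has a partition into classes $U_j$ $(j\in\Z_p)$ such that every edge goes from some $U_j$ to $U_{j+1}$ and every $G[U_j,U_{j+1}]$ is $(d,\gamma)$-expanding. For $p=1$, this just says that $G$ is $d$-regular and that its adjacency matrix has second singular value at most $(1-\gamma)d$. The case $p=2$ is the bipartite analogue.

\begin{theorem}\label{main}
There exists $n_0$ such that the following holds for all $n\ge n_0$ and $0<\gamma\le1$. Suppose that
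\begin{itemize}
\item[{\rm(i)}] $G$ is a digraph on $n$ vertices which is a $(d,\gamma)$-expander of period $1$ or $2$;
\item[{\rm(ii)}] $d\ge(\gamma^{-1}\log n)^{80}$.
\end{itemize}
Then $G$ has a Hamilton decomposition.
\end{theorem}

Our first corollary contains Theorem~\ref{dense}, with $\tau=\alpha/4$, and hence the approximate decomposition of~\cite{OS}. It allows the density and the expansion parameter to be polynomially small. Since we use neither of these earlier results, we also obtain a short proof of Kelly's conjecture for large tournaments.

\begin{corollary}\label{robust}
Let $n$ be sufficiently large and let $G$ be an $r$-regular robust $(\nu,\tau)$-outexpander on $n$ vertices, where $\nu\ge n^{-1/400}$ and $\tau\le r/(4n)$. Then $G$ has a Hamilton decomposition.
\end{corollary}

The second corollary strengthens the conclusion of the spectral results in~\cite{BJ} from one Hamilton cycle to a decomposition. Taking $\gamma=1/2$, it proves the conjecture from~\cite{DKL} for all $d\ge(2\log n)^{81}$.

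\begin{corollary}\label{undirected}
Let $n$ be sufficiently large, let $0<\gamma\le1$ and let $G$ be a $d$-regular graph on $n$ vertices with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Suppose that
\begin{itemize}
\item[{\rm(i)}] $\lambda_2\le(1-\gamma)d$, and either $G$ is bipartite or $\lambda_n\ge-(1-\gamma)d$;
\item[{\rm(ii)}] $d\ge(\gamma^{-1}\log n)^{81}$.
\end{itemize}
Then $G$ decomposes into $\lfloor d/2\rfloor$ Hamilton cycles and, if $d$ is odd, one perfect matching.
\end{corollary}

We have not optimised the exponents, but a polynomial dependence on $1/\gamma$ is necessary. Take two disjoint complete digraphs on $d+1$ vertices, and replace an edge $xy$ of the first and an edge $x'y'$ of the second by $xy'$ and $x'y$. The resulting digraph $G$ has no Hamilton decomposition, since only one edge leaves each half. On the other hand, $G[V(G),V(G)]$ is connected, so Cheeger's inequality shows that $G$ is a $(d,\gamma)$-expander with $\gamma=\Omega(d^{-4})$.

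We do not know whether the factor $\log n$ in Theorem~\ref{main} can be removed, so the conjecture from~\cite{DKL} remains open for smaller degrees. For fixed $\gamma$ and large constant $d$, even the existence of one Hamilton cycle is an open problem (see~\cite[Section~1]{Mu}). Note also that~\cite{OS,KO} give deterministic polynomial time algorithms, whereas our construction is randomised.

Section~\ref{sec:sketch} outlines the argument. In Section~\ref{sec:basic} we show how expansion passes to subgraphs, and in Section~\ref{sec:tools} we develop tools for constructing Hamilton cycles. Theorem~\ref{main} is proved in Section~\ref{sec:proof} and the corollaries in Section~\ref{sec:cor}.

\section{Sketch of the proof of Theorem~\ref{main}}\label{sec:sketch}

Suppose for simplicity that the period is $1$. Expansion is a property of the bipartite graph between tails and heads, so it is unaffected if we permute the heads. Thus, once we know that expanders are Hamiltonian, we can close any spanning linear forest into a Hamilton cycle, as long as an expanding bipartite graph joins its final vertices to its initial vertices (Lemma~\ref{close}). This quickly gives an approximate decomposition whose leftover is smaller than $G$ by a large power of $\gamma^{-1}\log n$ (Lemma~\ref{approx}).

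To obtain an exact decomposition we follow the general plan of~\cite{KO}. We set aside an absorber, decompose the rest approximately, and then cover the leftover by Hamilton cycles which use a few edges of the absorber. Our absorber has two parts. The first consists of expanding bipartite graphs $B_1,\dots,B_K$, arranged roughly like a blown-up cycle, so that every cycle in their union uses an edge of $B_K$. After the leftover has been covered, what remains of each $B_t$ is regular, and so splits into perfect matchings. The graph $B_K$ is denser than the others. We can therefore use it to close up all the matchings of $B_1,\dots,B_{K-1}$ into Hamilton cycles. This leaves an unknown collection of perfect matchings between the two small vertex classes $X$ and $Y$ of $B_K$.

The second part of the absorber consists of \emph{routers}. A router is a union of three spanning systems of paths from $Y$ to $X$. Given any three perfect matchings from $X$ to $Y$, its edges can be redistributed so as to complete all three matchings to Hamilton cycles. Routers for a single cycle were introduced by Bowtell, Montgomery, M\"uyesser and Pokrovskiy (see~\cite[Section~4]{Mu}), and they can be built from long even cycles~\cite{HMMP,Mu}. However, they leave some of their edges unused, which we cannot afford.

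The key point is a gadget in which every edge is always used. It consists of three antidirected paths with common ends, whose edges are shared among three future Hamilton cycles in one of two ways. For suitable path lengths, changing from one way to the other exchanges the ends of two paths in one of the cycles, and has no effect on how the other two are connected. So each of the three can be corrected independently, and no parity obstruction arises. The gadget can be viewed as a version, for graphs of large girth, of the $K_{2,3}$-exchanges which are used to correct parity in~\cite{KO}.

\section{Notation and basic properties of expanders}\label{sec:basic}

\subsection{Notation}

Logarithms are natural and $n$ is always sufficiently large. The digraph $G$ in Theorem~\ref{main} has no loops, but auxiliary digraphs may have them. Paths and cycles are directed unless stated otherwise. A \emph{linear forest} is a union of vertex-disjoint paths, where a path may consist of a single vertex. A \emph{$1$-factor} is a spanning union of vertex-disjoint cycles. We often use K\"onig's theorem that a regular bipartite graph decomposes into perfect matchings.

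We fix a real number $L\ge2\log n$, and call $\gamma$ \emph{admissible} if $L^{-1}\log n\le\gamma\le1/2$. In Sections~\ref{sec:basic} and~\ref{sec:tools}, $\gamma$ is always admissible and $p\in\{1,2\}$. All digraphs have at most $n$ vertices, and so do the vertex classes of all bipartite graphs. Note that $L^{-2}\le\gamma^2/\log^2n$, so a quantity which is $O(L^{-2})$ is smaller than any fixed multiple of $\gamma^2$. An event holds \emph{with high probability} if it fails with probability at most $n^{-10}$.

We write $\|\cdot\|$ for the operator norm and $J$ for an all-ones matrix. If $B$ is $d$-regular with classes of size $N$ and biadjacency matrix $A$, then $\sigma(B)=\|A-(d/N)J\|$. Deleting vertices does not increase $\sigma$. Deleting the edges of a subgraph of maximum degree $x$ increases $\sigma$ by at most $x$. In particular:
\begin{itemize}
\item[(D)] Removing a regular spanning subdigraph of degree $x\le\gamma d/4$ from a $(d,\gamma)$-expander leaves a $(d-x,\gamma/2)$-expander.
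\end{itemize}

Let $D$ be a $(d,\gamma)$-expander of period $p$. We denote its classes by $U_j$ and their common size by $N$. (So $U_1=U_2=V(D)$ if $p=1$.) A set $W\subseteq V(D)$ is \emph{$\delta$-sparse} if every vertex has at most $\delta d$ inneighbours and at most $\delta d$ outneighbours in $W$. By double counting, this implies that $|W\cap U_j|\le\delta N$.

\subsection{A sampling inequality}

We use the matrix Bernstein inequality.

\begin{theorem}[{\cite[Theorem~1.6]{Tr}}]\label{bernstein}
Let $Z_i$ be finitely many independent random $n_1\times n_2$ matrices with $\ex Z_i=0$ and $\|Z_i\|\le b$. Suppose that $\|\sum_i\ex Z_iZ_i^\tp\|$ and $\|\sum_i\ex Z_i^\tp Z_i\|$ are at most $v$. Then for all $t\ge0$,
\[
\pr\Big(\Big\|\sum_iZ_i\Big\|\ge t\Big)\le(n_1+n_2)\exp\Big(-\frac{t^2/2}{v+bt/3}\Big).
\]
\end{theorem}

\begin{lemma}\label{sample}
Let $A_1,\dots,A_s$ be $n_1\times n_2$ matrices, where $s,n_1,n_2\le n$. Suppose that $\|A_i\|\le b$ for all $i$, and that $\|\sum_iA_iA_i^\tp\|$ and $\|\sum_iA_i^\tp A_i\|$ are at most $b\Lambda$. Let $I$ be a uniformly random subset of $[s]$ of size $qs$. If $0<\eta\le1$ and $\eta^2q\Lambda\ge50b\log n$, then with probability at least $1-n^{-15}$,
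\[
\Big\|\sum_{i\in I}A_i-q\sum_{i\in[s]}A_i\Big\|\le\eta q\Lambda.
\]
\end{lemma}

\begin{proof}
First include each $i$ in $I$ independently with probability $q$. Apply Theorem~\ref{bernstein} to $Z_i:=(\mathbf 1_{i\in I}-q)A_i$ with $v:=qb\Lambda$. The failure probability is at most $2n\exp(-3\eta^2q\Lambda/8b)\le2n^{-17.5}$. Now condition on $|I|=qs$. This is the most likely size, so it has probability at least $1/(n+1)$.
\end{proof}

The hypotheses on the norms hold in each of the following cases.
\begin{itemize}
\item The $A_i$ are numbers in $\{0,1\}$ with sum at most $\Lambda$, and $b=1$.
\item The $A_i$ are permutation matrices, $b=1$ and $\Lambda=s$.
\item $A_i=a_ia_i^\tp$, where the $a_i$ are columns of a matrix $A$ with $\|a_i\|^2\le b$ and $\|A\|^2\le\Lambda$. Here $\|\sum_{i\in I}A_i\|$ is the squared norm of the submatrix formed by the columns in $I$.
\end{itemize}
The first case has the following consequence for a $(d,\gamma)$-expander.
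\begin{itemize}
\item[(S)] If $W$ is $(1/2)$-sparse and $100\log n/d\le\delta\le1$, then a uniformly random subset of $U_j\setminus W$ of any given size at most $\delta N/4$ is $\delta$-sparse with high probability.
\end{itemize}
Indeed, here $q\le\delta/2$, and we apply Lemma~\ref{sample} to each neighbourhood with $\eta=1$ and $\Lambda=\delta d/(2q)\ge d$.

\subsection{Regular spanning subgraphs}

\begin{lemma}\label{thin}
If $B$ is $(d,\gamma)$-expanding and $r$ is an integer with $L^2\le r\le d$, then $B$ has a spanning $(r,\gamma/2)$-expanding subgraph.
\end{lemma}

\begin{proof}
Decompose $B$ into $d$ perfect matchings and choose $r$ of them at random. Apply Lemma~\ref{sample} with $\eta=\gamma/2$. With high probability, the biadjacency matrix of their union differs from $r/d$ times that of $B$ by a matrix of norm at most $\gamma r/2$.
\end{proof}

\begin{lemma}\label{regularise}
Let $1/d\le\eta\le\gamma^2/100$. Let $B$ be a bipartite graph with classes $X,Y$ of equal size, all degrees $(1\pm\eta)d$, and $\sigma(B)\le(1-\gamma+\eta)d$. Then $B$ has a spanning $(r,\gamma/2)$-expanding subgraph, where $r:=\lfloor(1-3\eta/\gamma)d\rfloor\ge(1-4\eta/\gamma)d$.
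\end{lemma}

\begin{proof}
Let $N:=|X|$, $d_0:=(1-\eta)d$, $\omega:=2\eta d$ and $g:=(\gamma-2\eta)d\ge\omega$. By the max-flow min-cut theorem, $B$ has an $r$-regular spanning subgraph if $e(S,T)\ge r(|S|+|T|-N)$ for all $S\subseteq X$ and $T\subseteq Y$. By symmetry we may assume that $|S|\le|T|$. Put $s:=|S|$ and $t:=N-|T|$, so that $s+t\le N$. We may also assume that $s>t$.

Let $a:=e(S,T)$ and $b:=e(X\setminus S,Y\setminus T)$. Comparing the degree sums of $S$ and $Y\setminus T$ gives $a-b\ge d_0(s-t)-\omega t$. By Weyl's inequality, the second smallest Laplacian eigenvalue of $B$ is at least $d_0-\sigma(B)\ge g$. The set $S\cup(Y\setminus T)$ contains at most half of the vertices, and $a+b$ edges leave it. Hence $a+b\ge g(s+t)/2\ge gt$. It follows that
\[
(g+\omega)a\ge g(a-b)+\omega(a+b)\ge gd_0(s-t).
\]
Since $gd_0/(g+\omega)=(1-\eta)(1-2\eta/\gamma)d\ge r$, there is an $r$-regular spanning subgraph $B'$. We deleted at most $5\eta d/\gamma$ edges at each vertex, so $\sigma(B')\le(1-\gamma+6\eta/\gamma)d\le(1-\gamma/2)r$.
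\end{proof}

Taking $\eta=\gamma^2/100$ shows that expansion survives small deletions of vertices and edges.

\begin{lemma}\label{perturb}
Let $B$ be $(d,\gamma)$-expanding with $d\ge L^2$. Let $B'$ be a non-empty subgraph of $B$ with classes of equal size and minimum degree at least $(1-\gamma^2/100)d$. Then $B'$ has a spanning $(r,\gamma/2)$-expanding subgraph, where $r:=\lfloor(1-3\gamma/100)d\rfloor\ge d/2$.\qed
\end{lemma}

\subsection{Random pairs of sets}

The next lemma is a variant of a sampling result which M\"uyesser~\cite{Mu} proves in the same way and attributes to Ferber, Han, Mao and Vershynin~\cite{FHMV}. We need to be able to delete a sparse set between the two rounds of sampling.

Let $D$ be a $(d,\gamma)$-expander of period $p$ with vertex set $V$. Obtain $\bar A$ from its adjacency matrix by subtracting $d/N$ from every entry in $\bigcup_jU_j\times U_{j+1}$. Then $\|\bar A\|\le(1-\gamma)d$, and each row and column of $\bar A$ has squared norm at most $d$. Call a set $S\subseteq U_j$ of size $qN$ \emph{$\eta$-typical} if
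\begin{itemize}
\item each vertex of $U_{j+1}$ has $(1\pm3\eta)qd$ inneighbours in $S$, and each vertex of $U_{j-1}$ has $(1\pm3\eta)qd$ outneighbours in $S$;
\item $\|\bar A[S,V]\|^2$ and $\|\bar A[V,S]\|^2$ are at most $(1+3\eta)q(1-\gamma)^2d^2$.
\end{itemize}

\begin{lemma}\label{inherit}
Let $D$ be as above and let $m=qN$. Suppose that $4q\le\eta\le\gamma^2/300$ and $\eta^2qd\ge600\log n$, and that $W$ is $(\eta/2)$-sparse.
\begin{itemize}
\item[{\rm(i)}] A uniformly random $m$-subset of $U_j\setminus W$ is $\eta$-typical with high probability.
\item[{\rm(ii)}] Let $S\subseteq U_j$ be an $\eta$-typical $m$-set, and let $T$ be a uniformly random $m$-subset of $U_{j+1}\setminus(W\cup S)$. Then with high probability, $D[S,T]$ has a spanning $(r,\gamma/2)$-expanding subgraph with $r\ge(1-12\eta/\gamma)qd$. The same holds for $D[T,S]$ if $T$ is chosen from $U_{j-1}\setminus(W\cup S)$.
\end{itemize}
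In particular, the conclusion of {\rm(ii)} holds with high probability for a uniformly random pair of disjoint $m$-sets $S\subseteq U_j\setminus W$ and $T\subseteq U_{j+1}\setminus W$.
\end{lemma}

\begin{proof}
For (i) we only use that $W$ is $\eta$-sparse. We sample a proportion $q'$ of $U_j\setminus W$, where $q\le q'\le q/(1-\eta)$. Each relevant neighbourhood has between $(1-\eta)d$ and $d$ vertices outside $W$. So the degree conditions follow from Lemma~\ref{sample} with $b=1$ and $\Lambda=d$. The norm conditions follow by applying Lemma~\ref{sample} to the rows and to the columns of $\bar A$, with $b=d$ and $\Lambda=(1-\gamma)^2d^2\ge d^2/4$.

In (ii), the set $W\cup S$ is $\eta$-sparse. So we may assume that $T$ is $\eta$-typical, and then all degrees in $D[S,T]$ are $(1\pm3\eta)qd$. Each column of $\bar A[S,V]$ has squared norm at most $(1+3\eta)qd+m(d/N)^2\le3qd$. Apply Lemma~\ref{sample} to these columns with $b=3qd$ and $\Lambda=(1+3\eta)q(1-\gamma)^2d^2$. This gives $\|\bar A[S,T]\|\le(1+3\eta)(1-\gamma)qd$. The biadjacency matrix of $D[S,T]$ differs from $\bar A[S,T]$ by a matrix of rank one, so $\sigma(D[S,T])\le(1-\gamma+3\eta)qd$. Now apply Lemma~\ref{regularise} with $3\eta$ and $qd$ in place of $\eta$ and $d$. The argument for $D[T,S]$ is symmetric. In each case the total failure probability is $O(n^{-14})$.
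\end{proof}

\section{Tools for finding paths, routers and Hamilton cycles}\label{sec:tools}

Throughout this section, let $\ell:=\lceil2L\rceil$.

\subsection{Connecting pairs of vertices}

A \emph{pattern} of length $h$ specifies, for each of the $h$ edges of an oriented path, whether it points forwards or backwards. A \emph{request} consists of distinct vertices $a,b$ and a pattern whose length lies between $3\ell$ and $5\ell$. If $p=2$, we require that the length is even exactly when $a$ and $b$ lie in the same class. As in~\cite{BJ}, we satisfy requests by random walks. We only need an upper bound on how often a neighbourhood is visited, so a greedy procedure suffices.

\begin{lemma}\label{link}
Let $D$ be a $(d,\gamma)$-expander of period $p$, and let $W$ be $\delta$-sparse, where $\log n/d\le\delta\le10^{-6}L^{-2}$. Consider a family of requests with ends in $W$, in which each vertex is an end at most three times and at most two different patterns occur. Then the two ends of each request can be joined by an oriented path with the given pattern, so that
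\begin{itemize}
\item[{\rm(i)}] the interiors of these paths are disjoint from each other and from $W$;
\item[{\rm(ii)}] the union of $W$ and all these interiors is $2000L\delta$-sparse.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P$ be the adjacency matrix of $D$ divided by $d$. Any non-empty product $\Pi$ of copies of $P$ and $P^\tp$ is doubly stochastic, and its entries are at most $1/d$. Moreover:
\begin{itemize}
\item[$(*)$] Each row and each column of $\Pi$ has total weight at most $\delta'$ on any $\delta'$-sparse set.
\end{itemize}
Indeed, this holds for $P$ and $P^\tp$, and the rows and columns of $\Pi$ are averages of rows and columns of these matrices.

Fix a request from $a$ to $b$ of length $h$. Let $P_i:=P$ if its $i$th edge points forwards and $P_i:=P^\tp$ otherwise, and put $\Pi_{i,j}:=P_{i+1}\cdots P_j$. We have $(1-\gamma)^\ell\le n^{-2}$. So if $j-i\ge\ell$, then each entry of $\Pi_{i,j}$ is $(1\pm1/2)/N$ or $0$, according to whether its row and column lie in classes compatible with $j-i$ steps. In particular, $\Pi_{0,h}(a,b)\ge1/(2N)$.

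Let $w_0\dots w_h$ be a uniformly random walk from $a$ to $b$ with the given pattern. For $0<i<h$ and any vertex $v$,
\begin{equation}\label{visit}
\pr(w_i=v)=\frac{\Pi_{0,i}(a,v)\,\Pi_{i,h}(v,b)}{\Pi_{0,h}(a,b)}\le
\begin{cases}3\,\Pi_{0,i}(a,v)&\text{if }i\le h-\ell,\\ 3\,\Pi_{i,h}(v,b)&\text{otherwise.}\end{cases}
\end{equation}
For $0<i<j<h$,
\[
\pr(w_i=w_j)=\frac{\sum_v\Pi_{0,i}(a,v)\,\Pi_{i,j}(v,v)\,\Pi_{j,h}(v,b)}{\Pi_{0,h}(a,b)}\le\frac3d.
\]
To see this, note that one of the three factors spans at least $\ell$ steps, and so is at most $3/(2N)$. Of the other two, one sums to $1$ over $v$ and the other is at most $1/d$.

Put $\delta':=2000L\delta$. We deal with the requests in turn. Let $W'$ consist of $W$ and the interiors chosen so far, and stop if $W'$ is not $\delta'$-sparse. Otherwise, by $(*)$ and the bounds above, the random walk for the next request has a repeated internal vertex or an internal vertex in $W'$ with probability at most $15\ell\delta'+38\ell^2/d\le1/2$. Choose the walk conditioned on avoiding these events. This at most doubles the probabilities in~(\ref{visit}).

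It remains to show that $W'$ is likely to stay sparse. Fix a vertex $v$, a pattern and a position $i$. By $(*)$, the bounds in~(\ref{visit}) sum to at most $9\delta$ over all requests with this pattern. Summing over both patterns and all positions gives at most $90\ell\delta$. Now fix an in- or outneighbourhood, and let $Z_j$ be the number of internal vertices of the $j$th path that lie in it (with $Z_j:=0$ if we have stopped). Then $0\le Z_j\le5\ell$. Moreover, the expectation of $Z_j$ given the past is at most a number $\mu_j$, where the $\mu_j$ are deterministic and $\sum_j\mu_j\le180\ell\delta d$. Since $e^x\le1+2x$ on $[0,1]$, we obtain $\ex\exp(\sum_jZ_j/5\ell)\le e^{72\delta d}$. Hence
\[
\pr\Big(\sum_jZ_j\ge500\ell\delta d\Big)\le e^{-28\delta d}\le n^{-28}.
\]
As $(500\ell+1)\delta\le\delta'$, with high probability the procedure never stops and (ii) holds.
\end{proof}

\subsection{Exchanging edges between three linear forests}

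\begin{lemma}\label{switch}
Let $D$ be a $(d,\gamma)$-expander of period $p$ with $d\ge L^8$, and let $W$ be $L^{-4}$-sparse. Let $S\subseteq W\cap U_2$ and $T\subseteq W\cap U_1$ be disjoint sets of size $m\ge1$. Then $D$ contains edge-disjoint linear forests $F_1,F_2,F_3$ with the following properties.
\begin{itemize}
\item[{\rm(i)}] Each $F_c$ consists of $m$ paths from $S$ to $T$ with no internal vertices in $W$.
\item[{\rm(ii)}] $W\cup V(F_1)\cup V(F_2)\cup V(F_3)$ is $(\gamma^2/600)$-sparse.
\item[{\rm(iii)}] If $p=1$, then $m$ divides $N-|V(F_1)|$.
\item[{\rm(iv)}] For each $c$, let $M_c$ be a set of ordered pairs, not necessarily edges of $D$, which is disjoint from $E(F_c)$. Suppose that each $F_c\cup M_c$ is a $1$-factor on $V(D)$ in which every cycle meets $S$. Then the edges of $F_1\cup F_2\cup F_3$ can be partitioned into $F_1',F_2',F_3'$ so that each $F_c'\cup M_c$ is a Hamilton cycle.
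\end{itemize}
\end{lemma}

\begin{proof}
We refer to $c\in\Z_3$ as a \emph{colour}. Write $S=\{s_1,\dots,s_m\}$ and $T=\{t_1,\dots,t_m\}$.

\medskip\noindent\emph{Step 1: the gadgets.}
We construct a gadget for each pair $(c_0,j)\in\Z_3\times[m-1]$, and call $c_0$ its \emph{active} colour. The gadget consists of two vertices $u,u'\in U_1$ and three internally disjoint oriented paths $\Theta_1,\Theta_2,\Theta_3$ from $u$ to $u'$. Along each path the edges point alternately forwards and backwards, starting with a forward edge. The paths $\Theta_{c_0}$ and $\Theta_{c_0+1}$ have length $4\ell$, and $\Theta_{c_0+2}$ has length $4\ell+2$. So every vertex of the gadget is either a source in $U_1$ or a sink in $U_2$, and $u,u'$ are sources.

To find the gadgets, choose their $6(m-1)\le6L^{-4}N$ vertices $u,u'$ at random from $U_1\setminus W$. By (S), we may assume that together with $W$ they form a $25L^{-4}$-sparse set. Lemma~\ref{link} now gives vertex-disjoint gadgets which avoid $W$. The union $W'$ of their vertex sets with $W$ is $O(L^{-3})$-sparse.

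Consider one gadget. Let $O_c$ and $E_c$ be the sets of edges in odd and even positions on $\Theta_c$. The gadget has two \emph{states}:
\[
\text{in state $0$, colour $c$ gets }O_c\cup E_{c+1};\qquad\text{in state $1$, colour $c$ gets }E_c\cup O_{c+1}.
\]
In either state, every edge of the gadget gets exactly one colour.

\medskip\noindent\emph{Step 2: the effect of a change of state.}
The two edge sets of colour $c$ are the two perfect matchings of the oriented cycle $\Theta_c\cup\Theta_{c+1}$. This cycle has $2h$ edges, where $h=4\ell$ if $c$ is active and $h=4\ell+1$ otherwise. Label its sources $x_1,\dots,x_h$ and its sinks $y_1,\dots,y_h$ so that colour $c$ gets the edges $x_iy_i$ in state $0$ and the edges $x_iy_{i+1}$ in state $1$ (indices modulo $h$). We will add directed paths of colour $c$, called \emph{links}, from $y_i$ to $x_{i+1}$ for all $i\in[4\ell]$ if $c$ is not active, and for all $i\in[4\ell-2]$ if $c$ is active. In the following displays we omit the interiors of the links.

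If $c$ is not active, then $h$ is odd. In states $0$ and $1$ respectively, colour $c$ forms the path
\[
x_1y_1x_2y_2\dots x_hy_h\qquad\text{or}\qquad x_1y_2x_3y_4\dots x_hy_1x_2y_3\dots x_{h-1}y_h.
\]
These have the same vertex set and the same ends. If $c$ is active, then $h$ is even, and colour $c$ forms two paths:
\begin{align*}
\text{state $0$:}&\quad x_1y_1x_2y_2\dots x_{h-1}y_{h-1}\quad\text{and}\quad x_hy_h;\\
\text{state $1$:}&\quad x_1y_2x_3y_4\dots x_{h-1}y_h\quad\text{and}\quad x_hy_1x_2y_3\dots x_{h-2}y_{h-1}.
\end{align*}
These cover the same vertices in both states, but their final vertices are exchanged. We call the one or two paths formed in state $0$ the \emph{pieces} of colour $c$ in the gadget.

\medskip\noindent\emph{Step 3: the forests.}
Fix a colour $c$. Assign the two pieces of colour $c$ in gadget $(c,j)$ to the indices $j$ and $j+1$ respectively. For $c_0\ne c$, assign the piece of colour $c$ in gadget $(c_0,j)$ to $j$. For each $j\in[m]$, we use further links of colour $c$ to form a path which starts at $s_j$, traverses the pieces assigned to $j$ in some order, and ends at $t_j$. These $m$ paths will form $F_c$.

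Every link runs from $W'\cap U_2$ to $W'\cap U_1$, and each vertex is an end of at most one link of each colour. We ask for all links to have length $4\ell+1$, except that if $p=1$, we ask for length $4\ell+2$ for a suitable number of the $m$ links of colour $1$ which end in $T$. This lets us ensure (iii). One application of Lemma~\ref{link} to $W'$ now gives all links of all colours, with disjoint interiors outside $W'$. The forests $F_c$ are edge-disjoint and satisfy (i). The set in (ii) is $O(L^{-2})$-sparse, so (ii) holds as well.

\medskip\noindent\emph{Step 4: merging cycles.}
Let $M_1,M_2,M_3$ be as in (iv). Initially all gadgets are in state $0$, and the $1$-factor of colour $c$ is $F_c\cup M_c$. Consider each gadget $(c,j)$ once. If its two pieces of colour $c$ lie on different cycles of the current $1$-factor of colour $c$, change its state. By Step~2, this merges these two cycles. The vertex sets of all other cycles, in all three colours, stay the same, and so do the pieces of the other gadgets.

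So in each colour, two vertices which lie on a common cycle at some point continue to do so. After gadget $(c,j)$ has been considered, $s_j$ and $s_{j+1}$ lie on a common cycle of colour $c$. At the end, therefore, $S$ lies on one cycle of each colour. Every vertex initially shared a cycle with a vertex of $S$, so all three $1$-factors are now Hamilton cycles.
\end{proof}

\subsection{Closing linear forests into Hamilton cycles}

We first find one Hamilton cycle. The strategy of combining a router with matchings between random sets is that of~\cite{Mu}, where undirected graphs are considered.

\begin{lemma}\label{ham}
Every $(d,\gamma)$-expander $D$ of period $1$ with $d\ge L^8$ has a Hamilton cycle. Here $D$ may contain loops.
\end{lemma}

\begin{proof}
Let $m:=\lfloor N/(8L^4)\rfloor$, $q:=m/N$ and $\eta:=\gamma^2/300$. Then $4q\le\eta$ and $\eta^2qd\ge600\log n$. By (S) and Lemma~\ref{inherit}(i), there are disjoint $\eta$-typical $m$-sets $S,T$ whose union is $L^{-4}$-sparse. Apply Lemma~\ref{switch} with $W:=S\cup T$ to obtain $F_1,F_2,F_3$.

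The set $V(F_1)$ is $(\eta/2)$-sparse. Partition its complement uniformly at random into $m$-sets $V_1,\dots,V_h$. By Lemma~\ref{inherit} and a union bound, we may assume that each of
\[
D[T,V_1],\ D[V_1,V_2],\ \dots,\ D[V_{h-1},V_h],\ D[V_h,S]
\]
has a perfect matching. If $M_1$ is the union of these matchings, then $F_1\cup M_1$ is a $1$-factor of $D$ in which every cycle meets $S$. For $c=2,3$, let $M_c$ be any set of ordered pairs which completes $F_c$ to a cycle through all vertices. Lemma~\ref{switch}(iv) gives a Hamilton cycle $F_1'\cup M_1$, all of whose edges lie in $D$.
\end{proof}

The next lemma plays a similar role to~\cite[Lemma~6.5]{KO}, and is proved by the same idea.

\begin{lemma}\label{close}
Let $F$ be a linear forest on at most $n$ vertices. Let $X_1,\dots,X_K$ be a partition of the final vertices of its paths, and let $Y_1,\dots,Y_K$ be a partition of the initial vertices. Suppose that
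\begin{itemize}
\item[{\rm(i)}] for each $t\in[K]$, $B_t$ is a $(d_t,\gamma)$-expanding bipartite graph with classes $X_t,Y_t$, where $d_t\ge L^8$;
\item[{\rm(ii)}] for each $t<K$, some path of $F$ starts in $Y_t$ and ends in $X_{t+1}$.
\end{itemize}
Direct the edges of $B_t$ from $X_t$ to $Y_t$. Then there are perfect matchings $M_t$ of $B_t$ such that $F\cup M_1\cup\dots\cup M_K$ is a Hamilton cycle on $V(F)$.
\end{lemma}

\begin{proof}
Start with arbitrary perfect matchings $M_t$, which complete $F$ to a $1$-factor. Do the following for each $t$ in turn. Deleting $M_t$ breaks the cycles which meet $X_t$ into paths from $Y_t$ to $X_t$. Form a digraph whose vertices are these paths, with an edge from one path to another (or to itself) if $B_t$ joins the final vertex of the first to the initial vertex of the second. Up to a permutation of rows and columns, its adjacency matrix is the biadjacency matrix of $B_t$. So it has a Hamilton cycle by Lemma~\ref{ham}. Replace $M_t$ by the corresponding perfect matching of $B_t$. This merges all cycles which meet $X_t$ and leaves the others unchanged.

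At the end, each set $X_t\cup Y_t$ lies on a single cycle. By (ii), this is the same cycle for all $t$. Every cycle meets some $X_t$, so there is no other cycle.
\end{proof}

\subsection{Routers}

Let $X$ and $Y$ be disjoint sets of vertices of the same size in a digraph $D$. An \emph{$(X,Y)$-router} is a subdigraph $R$ of $D$ such that
\begin{itemize}
\item[(R1)] $R$ is the union of three edge-disjoint spanning linear forests of $D$, each of which has $Y$ as its set of initial vertices and $X$ as its set of final vertices;
\item[(R2)] for any three perfect matchings $M_1,M_2,M_3$ of ordered pairs from $X$ to $Y$, there is a partition of $E(R)$ into $E_1,E_2,E_3$ such that each $E_c\cup M_c$ is a Hamilton cycle on $V(D)$.
\end{itemize}

\begin{lemma}\label{router}
Suppose that $\gamma/2$ is also admissible, and let $D$ be a $(d,\gamma)$-expander of period $p$ with $d\ge2L^8$. Let $X\subseteq U_1$ and $Y\subseteq U_2$ be disjoint sets of size $m\ge1$ whose union is $(L^{-4}/5)$-sparse. Then $D$ contains an $(X,Y)$-router.
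\end{lemma}

\begin{proof}
By (S), there is an $m$-set $T\subseteq U_1\setminus(X\cup Y)$ such that $W:=X\cup Y\cup T$ is $L^{-4}$-sparse. Apply Lemma~\ref{switch} with $S:=Y$ to obtain $F_1,F_2,F_3$. These forests avoid $X$. Fix any perfect matching $M_0$ of ordered pairs from $X$ to $Y$.

For $c=1,2,3$ in turn, regard $F_c\cup M_0$ as a spanning linear forest by adding isolated vertices. For each $j\in\Z_p$, it has as many final vertices in $U_j$ as initial vertices in $U_{j+1}$. Consider the bipartite graph formed by the edges of $D$ between these two sets. Remove from it all edges of $F_1\cup F_2\cup F_3$, and all edges chosen for earlier values of $c$. By Lemma~\ref{switch}(ii), its minimum degree is still at least $(1-\gamma^2/600)d-5$. So by Lemma~\ref{perturb}, it has a spanning $(r,\gamma/2)$-expanding subgraph with $r\ge L^8$. If $p=2$, then any isolated vertex in $U_2$ verifies condition (ii) of Lemma~\ref{close}. Hence that lemma gives a set $M_c'$ of new edges of $D$ such that $F_c\cup M_0\cup M_c'$ is a Hamilton cycle.

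The union $R$ of the three forests $F_c\cup M_c'$ satisfies (R1). Given $M_1,M_2,M_3$ as in (R2), each $F_c\cup M_c'\cup M_c$ is a $1$-factor in which every cycle meets $Y$. So (R2) follows from Lemma~\ref{switch}(iv), applied to the sets $M_c'\cup M_c$.
\end{proof}

\subsection{An approximate decomposition}

Here we group the edges according to differences modulo a prime, as in Alon's work on linear arboricity~\cite{Al}.

\begin{lemma}\label{approx}
Suppose that $\gamma/8$ is also admissible. Then every $(d,\gamma)$-expander $D$ of period $p$ with $d\ge L^{78}$ contains at least $(1-7L^{-24})d$ edge-disjoint Hamilton cycles.
\end{lemma}

\begin{proof}
Let $\rho:=L^{-24}$ and let $k$ be a prime with $L^{26}\le k\le2L^{26}$. By Lemma~\ref{thin}, $D$ contains a spanning $(\lceil\rho d\rceil,\gamma/2)$-expander $D_1$. By (D), the remaining edges form a $(d-\lceil\rho d\rceil,\gamma/2)$-expander $D_0$.

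Let $m:=\lfloor N/k\rfloor$, so that $(1-\rho)/k\le m/N\le1/k$. Partition each $U_j$ uniformly at random into $m$-sets $V_{j,a}$ $(a\in\Z_k)$ and a remainder of $N-km<k$ vertices. Let $V_0$ be the union of the remainders. Apply Lemma~\ref{inherit} to $D_0$ with $\eta=L^{-25}$, and to $D_1$ with $\eta=\gamma^2/1200$. By a union bound, we may assume the following for all $j\in\Z_p$ and all distinct $a,b\in\Z_k$.
\begin{itemize}
\item[(a)] $D_0[V_{j,a},V_{j+1,b}]$ has a regular spanning subgraph of degree at least $(1-4\rho)d/k$.
\item[(b)] In $D_0$, every vertex of $U_j$ has at least $(1-4\rho)d/k$ inneighbours in $V_{j-1,a}$, and at least as many outneighbours in $V_{j+1,a}$.
\item[(c)] $D_1[V_{j,a},V_{j+1,b}]$ has a spanning $(r,\gamma/4)$-expanding subgraph for some $r\ge\rho d/(2k)$.
\end{itemize}
Note that $\rho d/k\ge L^{28}/2$. Let $g:=\lfloor(1-5\rho)d/k^2\rfloor$. We construct one Hamilton cycle for each triple $(s,a,i)$ with $s\in\Z_k\setminus\{0\}$, $a\in\Z_k$ and $i\in[g]$. The number of triples is $(k-1)kg\ge(1-7\rho)d$.

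By (a), each $D_0[V_{j,b},V_{j+1,b+s}]$ contains $kg$ edge-disjoint perfect matchings. Give a different one of them to each triple $(s,a,i)$ with $a\ne b$. Since $k$ is an odd prime, the matchings given to $(s,a,i)$ form a linear forest which spans $V(D)\setminus V_0$. For each $j$, it has $m$ paths from $V_{j,a+s}$ to $V_{j,a}$.

Next we insert the vertices of $V_0$. For each triple $(s,a,i)$ and each $x\in V_0\cap U_j$, add to the forest an unused edge of $D_0$ from $V_{j-1,a}$ to $x$, and an unused edge of $D_0$ from $x$ to $V_{j+1,a+s}$. We require that the $2|V_0|<4k$ edges added for one triple meet distinct paths of its forest. This can be done greedily. Indeed, at most $kg\le(1-5\rho)d/k$ triples need an edge in a given direction between $x$ and a given set $V_{j\pm1,b}$, so (b) always leaves at least $\rho d/k\ge4k$ choices.

Each triple $(s,a,i)$ now has a spanning linear forest. Its final vertices are obtained by removing $N-km$ vertices from each $V_{j,a}$. Its initial vertices are obtained by removing the same number from each $V_{j+1,a+s}$. We close these forests one at a time, using the $p$ graphs given by (c) for the pairs $(V_{j,a},V_{j+1,a+s})$. Each of these graphs serves only $g$ triples. So restricting it to unused edges, and to the current final and initial vertices, lowers its degrees by at most $g+k=O(L^{-2})\rho d/k$. Lemma~\ref{perturb} then gives a spanning $(r',\gamma/8)$-expanding subgraph with $r'\ge L^8$. If $p=2$, there is still a path from $V_{2,a+s}$ to $V_{2,a}$, since $m>4k$. So Lemma~\ref{close} completes each forest to a Hamilton cycle.
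\end{proof}

\section{The proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Parameters and layerings}

Let $G$ be as in Theorem~\ref{main}, with period $p$ and classes $U_j$ of size $N$. Replace $\gamma$ by $\gamma/2$, and then put $L:=16\gamma^{-1}\log n$. So $\gamma$ and $\gamma/16$ are admissible. Since $n$ is large, $d\ge L^{79}$. Let
\[
k:=\lceil L^5\rceil,\qquad f:=\lfloor d/L^{18}\rfloor,\qquad r_1:=\lfloor d/L^8\rfloor,\qquad r_2:=3\lfloor d/L^6\rfloor.
\]

We will use the following random construction for $\kappa=k$ and for $\kappa=4k$. Let $m:=\lceil N/\kappa\rceil$. Split $[N]$ into consecutive intervals $I_1,\dots,I_\kappa$ of size $m-1$ or $m$, with $|I_\kappa|=m$. Order each class $U_j$ uniformly at random. Write $U_j(I)$ for the set of vertices of $U_j$ whose position lies in $I$, modulo $N$. For $t\in[\kappa]$, if $p=1$, let
\[
X_t:=U_1(I_t),\qquad Y_t:=U_1(I_t+m),
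\]
and if $p=2$, let
\[
X_{2t-1}:=U_2(I_t),\qquad Y_{2t-1}:=X_{2t}:=U_1(I_t),\qquad Y_{2t}:=U_2(I_t+m).
\]
Put $K:=p\kappa$. We call the pairs $(X_t,Y_t)$ with $t\in[K]$ a \emph{random $\kappa$-layering}, and we call an edge \emph{layered} if it goes from $X_t$ to $Y_t$ for some $t$. The following properties always hold.
\begin{itemize}
\item[(L1)] The $X_t$ partition $V(G)$, and so do the $Y_t$. We have $|X_t|=|Y_t|\in\{m-1,m\}$, $X_K\subseteq U_1$ and $Y_K\subseteq U_2$.
\item[(L2)] $|Y_t\cap X_{t+1}|\ge m-2$ for all $t<K$.
\item[(L3)] Every cycle of layered edges has length at least $\kappa/3$ and contains an edge from $X_K$ to $Y_K$.
\end{itemize}
To see (L3), note that $I_t+m\subseteq I_{t+1}\cup I_{t+2}$ modulo $N$ (with indices modulo $\kappa$). So a layered edge increases the index of the set $X_t$ containing the current vertex by $1$, $2$ or $3$ modulo $K$. Moreover, $I_t+m\subseteq[N]$ for $t<\kappa$, so only edges from $X_K$ to $Y_K$ can wrap around.

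Each pair $(X_t,Y_t)$ is a uniformly random pair of disjoint sets of the given size in consecutive classes, and $0.9/\kappa\le|X_t|/N\le2/\kappa$. Apply Lemma~\ref{inherit} with $\eta=\gamma^2/1200$, and then Lemma~\ref{thin}. This gives the following.
\begin{itemize}
\item[(L4)] Let $G'\subseteq G$ be a fixed spanning $(d',\gamma/2)$-expander with $d'\ge d/2$. With probability $1-o(1)$, for all $t\in[K]$ and all integers $r$ with $L^2\le r\le d/(6\kappa)$, the graph $G'[X_t,Y_t]$ has a spanning $(r,\gamma/8)$-expanding subgraph.
\end{itemize}

\subsection{Setting aside the absorber}

We first reserve a digraph $Q$ with no short cycles, which will be used to balance the leftover edges. Take a $4k$-layering which satisfies (L4) for $G$. Let $Q$ be the union of one $f$-regular spanning subgraph of $G[X_t,Y_t]$ for each $t$. Then $Q$ is an $f$-regular spanning subdigraph of $G$. By (L3),
\begin{equation}\label{girth}
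\text{every cycle of $Q$ has length greater than $k$.}
\end{equation}
We have no further use for this layering.

By (D), $G-Q$ is a $(d-f,\gamma/2)$-expander. Take a new random $k$-layering. From now on, $X_t$, $Y_t$, $m$ and $K=pk$ refer to this layering. Say that an edge has \emph{type} $(a,b)$ if it goes from $X_a$ to $Y_b$. For edges of $G$, this forces $a\equiv b\pmod p$. We may assume that the following hold.
\begin{itemize}
\item[(A1)] $G-Q$ contains graphs $B_1,\dots,B_K$, where $B_t$ has classes $X_t,Y_t$. For $t<K$ the graph $B_t$ is $(r_1,\gamma/8)$-expanding, and $B_K$ is $(r_1+r_2,\gamma/8)$-expanding.
\item[(A2)] $X_K\cup Y_K$ is $(16/k)$-sparse in $G$.
\item[(A3)] Whenever $a\equiv b\pmod p$, $Q$ has at least $(m-1)f/(2k)$ edges of type $(a,b)$.
\end{itemize}
Indeed, (A1) follows from (L4) and (A2) from (S). For (A3), apply Lemma~\ref{sample} with $\eta=1/3$ to the outneighbourhoods in $Q$. It shows that every vertex of the class preceding $Y_b$ has at least $f/(2k)$ outneighbours in $Y_b$.

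Next we choose $r_2/3$ edge-disjoint $(X_K,Y_K)$-routers, one at a time, avoiding $Q$ and all the $B_t$. At each step, at most $f+r_1+r_2\le\gamma^2d/100$ inedges and outedges have been used at each vertex. Apply Lemma~\ref{perturb} to each $G[U_j,U_{j+1}]$. It shows that the unused edges contain a spanning $(d',\gamma/2)$-expander with $d'\ge d/2$. In this expander, $X_K\cup Y_K$ is $(32/k)$-sparse, so Lemma~\ref{router} provides the next router.

Let $R$ be the union of the routers. By (R1), each vertex has outdegree $r_2$ in $R$, except that those in $X_K$ have outdegree $0$. Similarly, each vertex has indegree $r_2$, except that those in $Y_K$ have indegree $0$. So the \emph{absorber}
\[
A:=R\cup B_1\cup\dots\cup B_K
\]
is an $(r_1+r_2)$-regular spanning subdigraph of $G$.

\subsection{Splitting the leftover into balanced forests}

By (D), $G-Q-A$ is a $(d',\gamma/2)$-expander with $d'\ge d/2\ge L^{78}$. Remove from it the Hamilton cycles given by Lemma~\ref{approx}. This leaves an $h$-regular digraph $H$ with $h\le7d/L^{24}$. It remains to find a Hamilton decomposition of $H\cup Q\cup A$.

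Let $\Delta:=f+h\le2f$ be the degree of $H\cup Q$. Let $s:=\lceil L^2\rceil$ and $r_0:=4k\Delta s$. Then
\begin{equation}\label{r0}
\Delta\le r_0\le9d/L^{11}.
\end{equation}
By the \emph{tails} and \emph{heads} of a linear forest we mean the tails and heads of its edges.

\begin{claim}\label{split}
The edges of $H\cup Q$ can be partitioned into $r_0$ linear forests $F$ (possibly empty) such that the following hold for each $F$ and each $t\in[K]$.
\begin{itemize}
\item[{\rm(i)}] $F$ has as many tails in $X_t$ as heads in $Y_t$.
\item[{\rm(ii)}] For each $y\in Y_t$, at most a $(2/s)$-fraction of its neighbours in $B_t$ are tails of $F$. For each $x\in X_t$, at most a $(2/s)$-fraction of its neighbours in $B_t$ are heads of $F$.
\end{itemize}
\end{claim}

\begin{proof}
Call a linear forest a \emph{packet} if it has at most $k$ edges, no isolated vertices, and the following property: for each $t$, it has either exactly one tail in $X_t$ and exactly one head in $Y_t$, or no tail in $X_t$ and no head in $Y_t$. We first partition $H\cup Q$ into packets.

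Each edge of $H$ of type $(a,a)$ is a packet on its own. For $a\ne b$, pair each edge of $H$ of type $(a,b)$ with an unused edge of $Q$ of type $(b,a)$ which is vertex-disjoint from it. This can be done greedily by (A3). Indeed, $H$ has at most $hm$ edges of type $(a,b)$, each of them meets at most $4f$ edges of $Q$, and $hm+4f<(m-1)f/(2k)$.

Now represent each edge of $H\cup Q$ of type $(a,b)$ by an arc from $a$ to $b$ in a multidigraph on $[K]$. Since $H\cup Q$ is regular and $|X_a|=|Y_a|$, each $a$ has equal in- and outdegree. The packets chosen so far correspond to loops and $2$-cycles. So the remaining arcs, which all come from $Q$, can be partitioned into cycles. Each of these stays in one residue class modulo $p$, and so has length at most $k$. The corresponding edges of $Q$ have distinct tails and distinct heads, and they contain no cycle by~(\ref{girth}). Hence they form a packet.

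A packet has at most $2k$ vertices, and each vertex lies in at most $2\Delta$ packets. So each packet meets fewer than $4k\Delta$ others, and we can partition the packets into $4k\Delta$ families of pairwise vertex-disjoint packets. Split each family into $s$ groups by assigning its packets independently and uniformly at random. The union $F$ of any group is a linear forest which satisfies (i).

Each packet has at most one tail in $X_t$. So if $y\in Y_t$ has degree $r$ in $B_t$, then the number of its neighbours which are tails of $F$ is binomially distributed with mean at most $r/s$. By Chernoff's bound, it exceeds $2r/s$ with probability at most $e^{-r/(3s)}\le n^{-10}$. The same applies to heads, and a union bound gives (ii).
\end{proof}

\subsection{Covering the leftover}

We extend the $r_0$ forests from Claim~\ref{split} to edge-disjoint Hamilton cycles, one at a time, using edges of $B_1,\dots,B_K$. Let $F$ be the next forest, and add isolated vertices to make it spanning. Let $X_t'$ be the set of its final vertices in $X_t$, and let $Y_t'$ be the set of its initial vertices in $Y_t$. By Claim~\ref{split}(i), $|X_t'|=|Y_t'|$. By Claim~\ref{split}(ii) and double counting, these sets omit at most $2m/s$ vertices of $X_t$ and $Y_t$ respectively.

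Restrict $B_t$ to $X_t'$ and $Y_t'$, and delete the edges used in earlier cycles. Each remaining vertex loses a fraction of at most $2/s+r_0/r_1$ of its edges, which is $O(L^{-2})$ by~(\ref{r0}). So Lemma~\ref{perturb} gives a spanning $(r,\gamma/16)$-expanding subgraph with $r\ge r_1/2\ge L^8$. For $t<K$, (L2) implies that $Y_t'\cap X_{t+1}'$ is non-empty, and any vertex of this set is a path of $F$. Thus Lemma~\ref{close} extends $F$ to a Hamilton cycle, as required.

These $r_0$ cycles cover $H\cup Q$ and use no edge of $R$. Let $B_t'$ be the unused part of $B_t$. Then $R\cup B_1'\cup\dots\cup B_K'$ is regular of degree $r_2+r_3$, where $r_3:=r_1+\Delta-r_0$. By~(\ref{r0}), we have $0\le r_3\le r_1$. Subtracting the degrees of $R$, we see that $B_t'$ is $r_3$-regular for $t<K$, and that $B_K'$ is $(r_2+r_3)$-regular.

\subsection{Decomposing the rest of the absorber}

For each $t<K$, decompose $B_t'$ into $r_3$ perfect matchings. For $i\in[r_3]$, let $F_i$ be the union of the $i$th matchings over all $t<K$. By (L1) and (L3), $F_i$ is a spanning linear forest whose set of final vertices is $X_K$ and whose set of initial vertices is $Y_K$.

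We close these forests into Hamilton cycles one at a time, using perfect matchings of $B_K'$. At each step, the unused part of $B_K'$ is a spanning subgraph of $B_K$ with minimum degree at least $r_2\ge(1-L^{-2})(r_1+r_2)$. So Lemma~\ref{perturb} applies, and Lemma~\ref{close} (with a single bipartite graph) gives the required matching.

The only edges which are still uncovered are those of the $r_2/3$ routers and those of an $r_2$-regular spanning subgraph of $B_K$. Decompose this subgraph into $r_2$ perfect matchings from $X_K$ to $Y_K$, and give three of them to each router. By (R2), each router and its three matchings together decompose into three Hamilton cycles. Every edge of $G$ now lies in exactly one of our Hamilton cycles, which proves Theorem~\ref{main}.\qed

\section{The proofs of Corollaries~\ref{robust} and~\ref{undirected}}\label{sec:cor}

We use the following form of Cheeger's inequality (see~\cite[Theorem~2.4]{HLW}). Suppose that in an $r$-regular graph, at least $\Phi r|W|$ edges leave every set $W$ which contains at most half of the vertices. Then the second largest eigenvalue is at most $(1-\Phi^2/2)r$.

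\begin{proof}[Proof of Corollary~\ref{robust}]
Let $V:=V(G)$, and note that $\tau\le1/4$. Robust expansion of a set of size $\lfloor n/2\rfloor$ shows that $r\ge\nu n$. Consider a set of $w\le n$ vertices of $G[V,V]$, consisting of a set $S$ in the class of tails and a set $T$ in the class of heads. The number of edges leaving it is $a+b$, where $a$ counts the edges of $G$ from $S$ to $V\setminus T$ and $b$ counts those from $V\setminus S$ to $T$. We claim that $a+b\ge\nu^2rw/8$.

Since $a-b=r(|S|-|T|)$, this holds if $|S|$ and $|T|$ differ by at least $\nu w/2$. So suppose that they do not. Then both lie between $w/4$ and $3w/4$. If $|S|<\tau n\le r/4$, then $b\ge3r|T|/4\ge rw/8$. Otherwise, $\tau n\le|S|\le(1-\tau)n$. Then at least $|S|+\nu n-|T|\ge\nu n/2$ vertices outside $T$ have at least $\nu n$ inneighbours in $S$, so $a\ge\nu^2n^2/2\ge\nu^2rw/2$. This proves the claim.

The second largest eigenvalue of the bipartite graph $G[V,V]$ is $\sigma(G[V,V])$. So by Cheeger's inequality, $G$ is an $(r,\gamma)$-expander of period $1$ with $\gamma:=\nu^4/128$. Finally,
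\[
(\gamma^{-1}\log n)^{80}\le(128\log n)^{80}n^{4/5}\le n^{399/400}\le r,
\]
so Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{undirected}]
Replacing each edge of $G$ by two opposite edges gives a $(d,\gamma)$-expander, of period $2$ if $G$ is bipartite and of period $1$ otherwise. So $G$ is Hamiltonian by Theorem~\ref{main}. If $d$ is odd, then $n$ is even, so $G$ has a perfect matching, which we remove. In either case, we now have a $2r$-regular graph $G'$ with $r=\lfloor d/2\rfloor$, whose associated digraph is a $(2r,\gamma/2)$-expander.

By Petersen's theorem, $G'$ decomposes into $r$ spanning $2$-regular subgraphs. Orient the cycles of the $i$th one to obtain a permutation matrix $P_i$. The adjacency matrix of $G'$ is then $A=\sum_i(P_i+P_i^\tp)$. Reverse each of these $r$ orientations independently with probability $1/2$. This gives an $r$-regular orientation of $G'$ with adjacency matrix
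\[
\frac A2+\sum_{i=1}^r\varepsilon_i\,\frac{P_i-P_i^\tp}{2},
\]
where the $\varepsilon_i$ are independent uniformly random signs. By Theorem~\ref{bernstein} with $b=1$ and $v=r$, the sum has norm greater than $\gamma r/4$ with probability at most $2n\exp(-\gamma^2r/64)<1$. So some orientation of $G'$ is an $(r,\gamma/4)$-expander of period $1$ or $2$. As $r\ge(4\gamma^{-1}\log n)^{80}$, it has a Hamilton decomposition by Theorem~\ref{main}, and hence so does $G'$.
\end{proof}

\end{document}
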